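\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\CA{\mathcal{A}}
\def\CF{\mathcal{F}}
\def\CG{\mathcal{G}}
\def\CK{\mathcal{K}}
\def\CM{\mathcal{M}}
\def\CO{\mathcal{O}}
\def\CQ{\mathcal{Q}}
\def\CU{\mathcal{U}}
\def\CW{\mathcal{W}}
\def\<{\langle}
\def\>{\rangle}
\def\one{\mathbf{1}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rank}{\operatorname{rank}}

\title{Exact tunneling rates for almost every smooth potential}
\author{Claude}
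\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for almost every smooth potential in dimension at least two, the Agmon distance gives the exact rate of semiclassical tunneling at every regular energy, whatever the classical dynamics in the well. Agmon's upper bound is then attained by all the eigenfunctions, on every open set, and all the shape resonances, however excited, have the width predicted by Gamow. We also identify the constant in Burq's resolvent estimate. These results follow from a unique continuation inequality with sharp exponent, whose proof makes essential use of the lack of analyticity.
\end{abstract}

\maketitle

\section{Introduction} \label{s1}

We study the tunnel effect for the operators
\begin{equation} \label{e1}
P=-h^2\Delta+V(x)
\end{equation}
on $L^2(\R^n)$, $n\geq2$, where $V$ is real and smooth but not analytic. Resonances are delicate to define for such potentials (see Martinez, Ramond and Sj\"ostrand \cite{MRS}). Bony, Michel and Ramond \cite{BMR} have shown that the propagator and the spectral shift function can still be expanded in terms of resonances, namely those of an operator whose potential is truncated at infinity. The lifetimes and the Breit--Wigner peaks predicted by these formulas depend on the imaginary parts of the resonances, which the formulas do not determine. Here we compute them at the exponential scale. The lack of analyticity, which is the difficulty in \cite{BMR}, is what makes this possible.

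The natural measure of tunneling at energy $E$ is the Agmon distance $d_E$, associated with the metric $(V-E)_+dx^2$. We consider three classical questions about its sharpness.

The first one concerns bound states. If $u_h$ is a normalized eigenfunction of energy close to $E$ in a connected well $\CW=\{V\leq E\}$, one expects that
\begin{equation} \tag{A} \label{A}
\Vert u_h\Vert_{L^2(\CU)}=e^{-(d_E(\CU,\CW)+o(1))/h}
\end{equation}
for every open set $\CU$. The upper bound is Agmon's estimate \cite{Ag}. Lower bounds are known for ground states and low lying states, by positivity or WKB constructions (Simon \cite{Si}, Helffer and Sj\"ostrand \cite{HS84}), and in dimension one (see Laurent and L\'eautaud \cite{LL}). For excited states in higher dimension, Toth and Wu \cite{TW} have proved reverse Agmon estimates near the well under a control assumption. In general, Carleman estimates only give a lower bound $e^{-C/h}$, even when $\CU\subset\CW$. In Section \ref{s3}, we prove \eqref{A} for almost every potential.

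The second question concerns the resolvent when $V$ decays at infinity. Burq \cite{Bu98,Bu02} has proved that its weighted norm is at most $e^{C/h}$ for any trapping (see also Cardoso and Vodev \cite{CV} and Datchev \cite{Da}). This estimate underlies the general results of \cite{BMR}. The constant $C$ comes from a Carleman weight and has no geometric meaning. Lower bounds have been obtained by Datchev, Dyatlov and Zworski \cite{DDZ} and by Datchev and Jin \cite{DJ}. In Section \ref{s4}, we show that almost every potential satisfies
\begin{equation} \tag{B} \label{B}
\big\Vert\<x\>^{-s}(P-\lambda-i0)^{-1}\<x\>^{-s}\big\Vert\leq e^{(2S(E)+o(1))/h}
\end{equation}
as $(h,\lambda)\to(0,E)$, where $S(E)$ is the largest Agmon distance from a well to the unbounded allowed region. The constant $2S(E)$ is optimal. When there is no well, the growth is subexponential, even in the presence of stable periodic orbits.

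The third question goes back to Gamow \cite{Ga}. For a well in an island, the resonances $z$ near $E$ should satisfy
\begin{equation} \tag{C} \label{C}
\vert\im z\vert=e^{-(2S(E)+o(1))/h}.
\end{equation}
Helffer and Sj\"ostrand \cite{HS86} have proved the upper bound, together with asymptotics at the bottom of the well for analytic potentials. Fujii\'e, Lahmar-Benbernou and Martinez \cite{FLM} have extended these asymptotics to potentials which are analytic only at infinity. Dalla Venezia and Martinez \cite{DVM} have treated highly excited states of analytic potentials under an additional condition on their localization. In Section \ref{s4}, we prove \eqref{C} for almost every potential and for all the shape resonances, without any assumption on the dynamics in the well.

None of these three statements holds for every potential. In a radial well, a state with angular momentum $L>0$ sees the barrier $V+L^2\vert x\vert^{-2}$ and tunnels less than predicted. Our results say that this behavior is exceptional among smooth potentials. They are all consequences of the inequality
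\begin{equation} \tag{D} \label{D}
\Vert u\Vert_{L^2(\CK)}\leq e^{(d+o(1))/h}\big(\Vert u\Vert_{L^2(\CU)}+\Vert(P-\lambda)u\Vert\big),\qquad d=\max_{x\in\CK}d_E(x,\CU),
\end{equation}
proved in Section \ref{s5} for confining potentials. At the exponential scale, it says that all quasimodes obey the Harnack inequality satisfied by positive solutions.

The mechanism is the following. The short wavelength components of a typical smooth potential are $\CO(h^\infty)$, but they are much larger than $e^{-\varepsilon/h}$. They scatter any wave in all directions, including the best one for tunneling, at a cost which is invisible at the exponential scale. The problem is to exclude destructive interferences for every state and every $h$. We do it by counting. The quasimodes at a given energy depend on $o(h^{1-n})$ parameters, whereas an abnormal decay between two neighboring balls imposes at least $ch^{1-n}$ independent conditions on the potential.

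The use of transversality for eigenfunctions goes back to Uhlenbeck \cite{Uh}. Sjöstrand \cite{Sj} has studied the distribution of resonances under random perturbations, which in his work depend on $h$. Here the potential is fixed. We also use the propagation of smallness of Logunov and Malinnikova \cite{LM}, the frequency function of Agmon and Nirenberg \cite{AN}, and the counting argument of Duistermaat and Guillemin \cite{DG}. We obtain nothing at critical energies, and the proof does not apply to random analytic potentials.

\section{General setting and notations} \label{s2}

The potential is a random perturbation of a given real function $V_0$, which satisfies one of the following assumptions.
\begin{enumerate}
\item[(H1)] $V_0\in C^\infty(\R^n)$ is bounded together with all its derivatives.
\item[(H2)] $V_0\in C^\infty(\R^n)$ and, for some $\rho>0$, $\vert\partial^\gamma V_0(x)\vert\lesssim\<x\>^{-\rho-\vert\gamma\vert}$ for all $\gamma\in\N^n$.
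\end{enumerate}
The second one is the hypothesis of \cite{BMR}. We fix $0\leq\theta\in C_0^\infty(\R^n)$ such that
\begin{equation} \label{e2}
\sum_{\nu\in\Z^n}\theta(x-\nu)=1,\qquad\sum_{\nu\in\Z^n}\nu\,\theta(x-\nu)=x .
\end{equation}
For instance, one can convolve two copies of the indicator function of $[-1/2,1/2]^n$ with an even mollifier. We also fix $\eta>0$, as small as we wish. For $\alpha=(j,\nu)\in\N\times\Z^n$, we set
\begin{equation} \label{e3}
W_\alpha(x)=\eta\,e^{-j^{3/2}-\vert2^{-j}\nu\vert}\,\theta(2^jx-\nu)\qquad\text{and}\qquad V=V_0+\sum_\alpha\omega_\alpha W_\alpha ,
\end{equation}
where the $\omega_\alpha$ are independent and uniformly distributed in $[-1,1]$. The sum belongs to a fixed compact subset of the Schwartz space, so that $V$ satisfies the same assumption as $V_0$. Its law depends neither on $h$ nor on $V_0$. A property which holds almost surely for each $V_0$ is thus prevalent in the sense of \cite{HSY}, and in particular holds on a dense set.

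We write $p(x,\xi)=\xi^2+V(x)$ and $\Phi^t=\exp(tH_p)$. The semiclassical Weyl quantization is denoted by $\Op$ (see \cite{DS,Zw}). Sobolev norms are the usual ones, and $\Vert\cdot\Vert$ is the norm of $L^2(\R^n)$. The Agmon distance $d_E(x,y)$ is the infimum of $\int(V-E)_+^{1/2}\vert dx\vert$ over the paths from $x$ to $y$. An energy $E$ is \emph{regular} if $\nabla V\neq0$ on $\{V=E\}$.

Assume that $V\geq E+2\delta$ on $\supp u\setminus\CK$ and that $\vert\lambda-E\vert\leq\delta$. Since $\int(V-\lambda)\vert u\vert^2\leq\Vert(P-\lambda)u\Vert\Vert u\Vert$, we have
\begin{equation} \label{e4}
\Vert u\Vert\lesssim\Vert u\Vert_{L^2(\CK)}+\Vert(P-\lambda)u\Vert .
\end{equation}

\section{Decay of the eigenfunctions} \label{s3}

The first application of \eqref{D} is a converse to Agmon's estimate.

\begin{theorem}[Exact decay of the eigenfunctions]\sl \label{t1}
Assume {\rm (H1)}. For almost every $\omega$, the following holds for all the regular energies $E<\liminf_{x\to\infty}V(x)$ such that $\CW=\{V\leq E\}$ is connected. If $u_h$ are normalized eigenfunctions of $P$ whose eigenvalues tend to $E$, then
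\[
\lim_{h\to0}h\ln\Vert u_h\Vert_{L^2(\CU)}=-d_E(\CU,\CW)
\]
for every bounded nonempty open set $\CU$.
\end{theorem}

\begin{proof}
The upper bound is Agmon's estimate (see \cite[Chapter 6]{DS}). For $\delta>0$ small, the set $\CK=\{V\leq E+2\delta\}$ is compact, and \eqref{e4} gives $\Vert u_h\Vert_{L^2(\CK)}\gtrsim1$. Since $d_E$ vanishes on $\CW\times\CW$, the quantity $\max_{\CK}d_E(\cdot,\CU)$ tends to $d_E(\CW,\CU)$ as $\delta\to0$. The lower bound then follows from Theorem \ref{t4} below.
\end{proof}

\begin{remark}\sl
In particular, no sequence of eigenfunctions is exponentially small on an open subset of the well. This fails for a radial well containing the origin. There, by Agmon's estimate in the radial variable, the eigenfunctions built on spherical harmonics of degree $l\sim L/h$, $L>0$, are exponentially small near $0$.
\end{remark}

\section{Resolvent and resonance widths} \label{s4}

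We now assume (H2). For $E>0$, the unbounded component of $\{V\leq E\}$ is called the sea, and we set
\[
S(E)=\max_{V(x)\leq E}d_E(x,\text{sea}).
\]
For a fixed $s>1/2$, let $\CM(h,\lambda)=\Vert\<x\>^{-s}(P-\lambda-i0)^{-1}\<x\>^{-s}\Vert$. As in \cite{BMR}, the relevant resonances are those of
\[
Q=-h^2\Delta+g_0(x/R)V(x),
\]
where $g_0\in C_0^\infty(\R^n;[0,1])$ is equal to $1$ near $B(0,1)$ and $R$ is large.

We use the following results, which hold uniformly for $\lambda$ in a compact subset of $]0,+\infty[$. Let $\chi\in C_0^\infty(\R^n)$ be equal to $1$ on a large enough ball. By Propositions 6.1 and 6.3 of \cite{BMR}, there exists $R_0$ such that
\begin{gather}
\CM\lesssim\big\Vert\chi(P-\lambda-i0)^{-1}\chi\big\Vert, \label{e5}\\
\big\Vert\<x\>^{-s}\one_{\vert x\vert>R_0}(P-\lambda-i0)^{-1}\<x\>^{-s}\big\Vert\lesssim h^{-1/2}\CM^{1/2}. \label{e6}
\end{gather}
By Corollary 6.5 of \cite{BMR}, the weighted resolvent of $Q$ has a norm comparable to $\CM$ for $R$ large enough. Since the potential of $Q$ has compact support, a bound on the real axis gives a resonance free region (see Vodev \cite{Vo} and \cite[Section 6.4]{DZ}). Hence, for some $C>0$,
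\begin{equation} \label{e7}
Q\text{ has no resonance in }\big\{\vert z-\lambda\vert\leq h^C\CM(h,\lambda)^{-1}\big\}.
\end{equation}

Our first result requires nothing on the trapping or on the number of wells.

\begin{theorem}[The constant in Burq's estimate]\sl \label{t2}
Assume {\rm (H2)}. For almost every $\omega$ and every regular energy $E>0$,
\begin{equation} \label{e8}
\limsup_{(h,\lambda)\to(0,E)}h\ln\CM(h,\lambda)\leq2S(E).
\end{equation}
Moreover, for $R$ large enough, any resonances $z_h$ of $Q$ which tend to $E$ satisfy
\begin{equation} \label{e9}
\liminf_{h\to0}h\ln\vert\im z_h\vert\geq-2S(E).
\end{equation}
\end{theorem}

\begin{proof}
We reduce to a confining potential. For each integer $A\geq1$, choose a smooth function $v_A$ equal to $0$ on $]-\infty,0]$ and to $A$ on $[1,+\infty[$, with $v_A'>0$ on $]0,1[$. Almost surely, Theorem \ref{t4} applies to all the operators $\widetilde P=P+v_A(\vert x\vert-R_1)$ with $A,R_1\in\N\setminus\{0\}$, since there are countably many of them.

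Increase $R_0$ so that $\supp\chi\subset B(0,R_0)$ and $V<E/2$ for $\vert x\vert\geq R_0$. Take $A>2E$ and $R_1>R_0+3$. For $R_1$ large, $E$ is regular for $\widetilde P$, because $V$ and $\nabla V$ vanish at infinity. Let
\[
\CU=\{R_0<\vert x\vert<R_0+1\},\qquad\CK=\{\vert x\vert\leq R_0+2;\ V(x)\leq E+2\delta\}.
\]
Given $\varepsilon>0$ and then $\delta$ small, every point of $\CK$ is joined to $\CU$ by a path in $B(0,R_1)$ of Agmon length at most $S(E)+\varepsilon$.

By \eqref{e5}, there exists $f$ of norm $1$ such that $u=(P-\lambda-i0)^{-1}\chi f$ satisfies $\Vert\chi u\Vert\gtrsim\CM$. Let $\widetilde\chi\in C_0^\infty(B(0,R_0+2))$ be equal to $1$ on $B(0,R_0+1)$. Then $(\widetilde P-\lambda)\widetilde\chi u=\chi f+[P,\widetilde\chi]u$. From \eqref{e6} and elliptic regularity,
\[
\Vert u\Vert_{L^2(\CU)}+\Vert(\widetilde P-\lambda)\widetilde\chi u\Vert\lesssim1+h^{-1/2}\CM^{1/2}.
\]
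Applying \eqref{e4} and Theorem \ref{t4} to $\widetilde\chi u$, we obtain
\[
\CM\lesssim e^{(S(E)+2\varepsilon)/h}\big(1+h^{-1/2}\CM^{1/2}\big)
\]
for $(h,\lambda)$ close to $(0,E)$. This proves \eqref{e8}. Finally, \eqref{e9} follows from \eqref{e7} with $\lambda=\re z_h$.
\end{proof}

These bounds are attained for a well in an island, that is under the assumption
\begin{enumerate}
\item[(H3)] The set $\{V\leq E\}$ has exactly two components, a compact well and the sea. No bounded trajectory of energy $E$ lies over the sea.
\end{enumerate}
If $V_0$ satisfies (H3) at a regular energy, so does $V$ for $\eta$ small. Under (H3), the resonances of $Q$ near $E$ with $\vert\im z\vert\leq h$ are in one-to-one correspondence with the Dirichlet eigenvalues of a neighborhood of the well (see Nakamura, Stefanov and Zworski \cite{NSZ}). Their number in a small fixed interval is thus of order $h^{-n}$.

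\begin{theorem}[Gamow's law for all the shape resonances]\sl \label{t3}
Assume {\rm (H2)}. For almost every $\omega$, every regular energy $E>0$ satisfying {\rm (H3)} and $R$ large enough, any resonances $z_h$ of $Q$ with $z_h\to E$ and $\vert\im z_h\vert\leq h$ satisfy
\[
\lim_{h\to0}h\ln\vert\im z_h\vert=-2S(E).
\]
Furthermore, \eqref{e8} is an equality.
\end{theorem}

\begin{proof}
In view of \eqref{e9}, it remains to bound the width from above. This is classical \cite{HS86}, and we recall the argument. Raise the potential of $Q$ above $E$ in a small neighborhood of the well. The energy $E$ is non-trapping for the resulting operator $Q_e$. Its truncated resolvent is therefore $\CO(h^{-1})$ for $z$ near $E$ with $\vert\im z\vert\leq h$ (see \cite[Section 6.2]{DZ}). A resonant state $u$ of $Q$ satisfies $u=(Q_e-z)^{-1}(Q_e-Q)u$. If the neighborhood is small enough, Agmon's estimate shows that $u$ and $\nabla u$ are $\CO(e^{-(S(E)-\varepsilon)/h})\Vert u\Vert_{L^2(B)}$ on the boundary of a large ball $B$. Green's formula
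\[
\im z\,\Vert u\Vert^2_{L^2(B)}=-h^2\im\int_{\partial B}\overline u\,\partial_ru
\]
gives the upper bound. Since such resonances exist, \eqref{e7} shows that \eqref{e8} is an equality.
\end{proof}

In particular, the Lorentzian in the Breit--Wigner formula of \cite[Corollary 4.5]{BMR} has height $e^{(2S(E)+o(1))/h}$.

\section{The unique continuation estimate} \label{s5}

This section is devoted to our main result.

\begin{theorem}[Unique continuation with sharp exponent]\sl \label{t4}
Assume {\rm (H1)}. For almost every $\omega$, the following holds. Let $E<\liminf_{x\to\infty}V(x)$ be a regular energy, $\CK$ a compact set, $\CU$ a nonempty open set and $\varepsilon>0$. Set $d=\max_{x\in\CK}d_E(x,\CU)$. There exists $h_0>0$ such that
\[
\Vert u\Vert_{L^2(\CK)}\leq e^{(d+\varepsilon)/h}\big(\Vert u\Vert_{L^2(\CU)}+\Vert(P-\lambda)u\Vert\big)
\]
for all $0<h<h_0$, $\lambda\in[E-h_0,E+h_0]$ and $u\in H^2(\R^n)$.
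\end{theorem}

We first parametrize the quasimodes. Given a ball $B$ and a pair $(h,\lambda)$, let
\[
J=\lceil h^{-3/5}\rceil,\qquad\CA=\big\{(J,\nu);\ \dist(2^{-J}\nu,B)\leq1\big\},\qquad P'=P-\sum_{\alpha\in\CA}\omega_\alpha W_\alpha .
\]
From \eqref{e3}, we have
\begin{equation} \label{e10}
\#\CA=e^{o(1/h)},\qquad\Vert P-P'\Vert\lesssim e^{-h^{-9/10}},\qquad\int W_\alpha=e^{-o(1/h)}\quad\text{for }\alpha\in\CA .
\end{equation}
We define
\[
\Pi=\one_{[\lambda-h^2,\lambda+h^2]}(P')\qquad\text{and}\qquad G=(P-\lambda+3h^2\Pi)^{-1}.
\]
The projector $\Pi$ does not depend on the variables $\omega_\alpha$, $\alpha\in\CA$. The spectrum of $P'-\lambda+3h^2\Pi$ avoids $]-h^2,h^2[$. Hence, for $h$ small, $G$ is given by a Neumann series in $P-P'$. It is real and selfadjoint, and it is $\CO(h^{-4})$ from $L^2$ to $H^2$.

For $g$ real in the range of $\Pi$, we consider $\Psi_g=(Gg)|_B\in H^1(B)$ as a function of $(\omega_\alpha)_{\alpha\in\CA}$. Its differential $d\Psi_g:\ell^2(\CA)\to H^1(B)$ satisfies
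\begin{equation} \label{e11}
\varphi(\partial_{\omega_\alpha}\Psi_g)=-\int W_\alpha\,(Gg)\,(G\varphi)\,dx,\qquad\varphi\in H^1(B)^*.
\end{equation}
We denote its singular values by $s_1\geq s_2\geq\cdots$.

Let $\beta,\varepsilon,c>0$, and set $\mu=e^{-\beta/h}$ and $k=\lfloor ch^{1-n}\rfloor$. We say that $(h,\lambda)$ is \emph{bad} for $(B,\beta,\varepsilon,c)$ if $\rank\Pi\leq\varepsilon k/(10\beta)$ and if some real $g$ in the range of $\Pi$ satisfies
\begin{equation} \label{e12}
\Vert g\Vert\leq1,\qquad\Vert\Psi_g\Vert_{H^1(B)}\leq\mu,\qquad s_k(d\Psi_g)\geq\mu\,e^{\varepsilon/h}.
\end{equation}
In other words, $Gg$ is much smaller on $B$ than its sensitivity to the potential in $k$ independent directions.

\begin{proposition}[Probability of a cancellation]\sl \label{p1}
For $h$ small enough, uniformly for $\lambda$ bounded, the probability that $(h,\lambda)$ is bad is at most $e^{-\varepsilon k/(2h)}$.
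\end{proposition}

\begin{proof}
We fix the variables $\omega_\alpha$, $\alpha\notin\CA$. This fixes $\Pi$, and we may assume that the rank condition holds. The real unit ball of its range has a $\mu^2$-net with at most $(3\mu^{-2})^{\rank\Pi}\leq e^{\varepsilon k/(3h)}$ points. Replace $g$ by the closest point of the net, and $G$ by its Neumann series truncated at the order $N=\lceil1/h\rceil$. By \eqref{e10}, this changes $\Psi_g$ and $d\Psi_g$ by at most $\mu$. For each point of the net, we obtain a polynomial map $F:\R^\CA\to H^1(B)$ of degree at most $N$. If $(h,\lambda)$ is bad, one of these maps satisfies
\[
\Vert F\Vert\leq2\mu\qquad\text{and}\qquad s_k(dF)\geq\mu\,e^{\varepsilon/h}/2 .
\]
For $I\subset\CA$ with $k$ elements, let $\mathcal J_I$ be the Jacobian of $F$ with respect to $\omega_I=(\omega_\alpha)_{\alpha\in I}$, that is the square root of the Gram determinant of the partial derivatives. The Cauchy--Binet formula gives $\sum_I\mathcal J_I^2\geq s_k(dF)^{2k}$. Thus $\mathcal J_I\geq\varrho^k$ for some $I$, where
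\[
\varrho=\frac{\mu\,e^{\varepsilon/h}}{2\sqrt{\#\CA}} .
\]

Fix $F$, $I$ and the variables outside $I$, and let
\[
Z=\big\{\omega_I\in[-1,1]^k;\ \Vert F\Vert\leq2\mu\text{ and }\mathcal J_I\geq\varrho^k\big\}.
\]
The map $F$ takes its values in a finite dimensional Euclidean space. Let $\Gamma$ be a linear map from this space to $\R^k$ with independent standard Gaussian entries. At a given point of $Z$, Markov's inequality gives $\vert\Gamma F\vert\leq4\sqrt k\,\mu$ with probability at least $3/4$. Moreover, $\vert\det d(\Gamma F)\vert/\mathcal J_I$ has the law of the absolute determinant of a standard Gaussian $k\times k$ matrix. The latter is the product of the distances of each column to the span of the previous ones, and each distance is smaller than $1/(4k)$ with probability at most $1/(4k)$. Hence $\vert\det d(\Gamma F)\vert\geq(\varrho/4k)^k$ with probability at least $3/4$.

By Fubini's theorem, there exists $\Gamma$ for which both inequalities hold on a subset of $Z$ of measure at least $\vert Z\vert/2$. By B\'ezout's theorem, a point of $\R^k$ has at most $N^k$ nondegenerate preimages under $\Gamma F$. The area formula yields
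\[
\frac{\vert Z\vert}2\Big(\frac\varrho{4k}\Big)^k\leq N^k\big(8\sqrt k\,\mu\big)^k,\qquad\text{and so}\qquad\vert Z\vert\leq e^{(-\varepsilon+o(1))k/h}.
\]
It remains to sum over the net and over the sets $I$, whose number is at most $(\#\CA)^k=e^{o(k/h)}$.
\end{proof}

For $A\in\N$, let $\CG_A$ be the set of the pairs $(h,\lambda)$ with $0<h\leq1$, $\vert\lambda\vert\leq A$ and $1/h,\lambda\in e^{-Ai}\Z$, where $i=\lfloor1/h\rfloor$. It contains $\CO(e^{2Ai})$ pairs for each $i$, whereas $k/h\gtrsim i^2$ since $n\geq2$. By the Borel--Cantelli lemma, the following holds almost surely:
\begin{equation} \label{e13}
\begin{gathered}
\text{for all $A$, all rational balls $B$ and all rational $\beta,\varepsilon,c>0$,}\\
\text{only finitely many pairs of $\CG_A$ are bad for $(B,\beta,\varepsilon,c)$.}
\end{gathered}
\end{equation}

We will show that an abnormal decay produces bad pairs. This requires three lemmas, whose proofs are given in Section \ref{s6}. The first one bounds the number of parameters.

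\begin{lemma}[Multiplicities]\sl \label{l1}
For almost every $\omega$ and every regular energy $E<\liminf_{x\to\infty}V(x)$, the number of eigenvalues of $P$ in $[\lambda-2h^2,\lambda+2h^2]$ is $o(h^{1-n})$ as $(h,\lambda)\to(0,E)$. In particular, $\rank\Pi=o(h^{1-n})$.
\end{lemma}

The two other lemmas are deterministic. The next one shows that two solutions always overlap at a scale seen by the potential.

\begin{lemma}[Local estimates]\sl \label{l2}
There exists $C>0$ such that the following holds for $x_0$ and $\lambda$ in given bounded sets and $0<r\leq1$. We write $B_r=B(x_0,r)$.

$i)$ For $h$ small depending on $r$ and for $f\in L^2(B_{5r})$, the equation $(P-\lambda)w=f$ has a solution in $B_{5r}$ with $\Vert w\Vert_{L^2(B_{5r})}\leq e^{Cr/h}\Vert f\Vert_{L^2(B_{5r})}$. It can be taken real if $f$ is real.

$ii)$ Let $u$ be a real solution of $(P-\lambda)u=0$ in $B_{3r}$ with $\sup_{B_{2r}}\vert u\vert\leq e^N\sup_{B_r}\vert u\vert$. For every measurable $Z\subset B_r$ with $\vert Z\vert\geq8^{-n}\vert B_r\vert$,
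\[
\sup_Z\vert u\vert\geq e^{-C(1+N+r/h)}\sup_{B_r}\vert u\vert .
\]

$iii)$ Let $u,v$ be two solutions as in $ii)$ with $N=Kr/h$. For $h$ small depending on $r$ and $K$, there exists $\alpha=(J,\nu)$ such that $\supp W_\alpha\subset B_{2r}$ and
\[
\Big\vert\int W_\alpha uv\,dx\Big\vert\geq e^{-C(K+1)r/h}\sup_{B_r}\vert u\vert\,\sup_{B_r}\vert v\vert .
\]
\end{lemma}

The last lemma provides the conditions. It says that two neighboring balls communicate through at least $ch^{1-n}$ channels, at the Agmon rate.

\begin{lemma}[Open channels]\sl \label{l3}
Let $V(x_1)\neq E$, $\kappa=(V(x_1)-E)_+^{1/2}$, and let $e$ be a unit vector. There exists $C>0$ with the following property. Let $0<\sigma<1/10$, then let $\ell>0$ be small enough, and set $r=\sigma\ell$ and $x_2=x_1+\ell e$. Let $B\supset B(x_2,r)$ be a ball. There exists $c>0$ such that, for $(h,\lambda)$ close to $(0,E)$, one can find a complex space $\CF$ of distributions supported in $B(x_2,r)$, with $\dim\CF\geq2ch^{1-n}$, and a norm $\vert\varphi\vert\gtrsim\Vert\varphi\Vert_{H^1(B)^*}$ on $\CF$, such that
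\begin{equation} \label{e14}
e^{-(\kappa\ell+Cr)/h}\vert\varphi\vert\leq\sup_{B(x_1,r)}\vert G\varphi\vert\leq\sup_{B(x_1,2r)}\vert G\varphi\vert\leq e^{-(\kappa\ell-Cr)/h}\vert\varphi\vert
\end{equation}
for all $\varphi\in\CF$ with $\Pi G\varphi=0$.
\end{lemma}

Note that the condition $\Pi G\varphi=0$ makes $v=G\varphi$ an exact solution of $(P-\lambda)v=\varphi$.

\begin{proof}[Proof of Theorem \ref{t4}]
Fix $\omega$ such that \eqref{e13} and Lemma \ref{l1} hold. Since $P$ is real, it is enough to consider real functions. Consider a sequence $(h,\lambda,u)$ with $h\to0$, $\lambda\to E$, $u$ real and $\Vert u\Vert=1$, and let $f=(P-\lambda)u$. After extraction, $h\ln\Vert u\Vert_{L^2(B)}$ has a limit in $[-\infty,0]$ for every rational ball $B$. Let $\psi(x)$ be the infimum of these limits over the rational balls containing $x$. The function $\psi$ is upper semicontinuous, and
\begin{equation} \label{e15}
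\liminf h\ln\Vert u\Vert_{L^2(\Omega)}\geq\sup_\Omega\psi,\qquad\limsup h\ln\Vert u\Vert_{L^2(L)}\leq\max_L\psi,
\end{equation}
for $\Omega$ open and $L$ compact. Suppose that $\Vert f\Vert\lesssim e^{-a/h}$ for some $a>0$, and set $\psi_a=\max(\psi,-a)$. In the first three steps, we prove that
\begin{equation} \label{e16}
\vert\psi_a(x)-\psi_a(y)\vert\leq d_E(x,y)\qquad\text{for all }x,y\in\R^n .
\end{equation}
We can assume that $(h,\lambda)\in\CG_A$ with $A>a+\vert E\vert+1$. Indeed, $h^2\Delta u$ is bounded in $L^2$, so moving $(h,\lambda)$ to a nearest point of $\CG_A$ changes neither $\psi$ nor the bound on $f$.

\emph{Step 1.} Let $V(x_1)\neq E$, and let $\phi$ be a smooth function such that $\psi_a\leq\phi$ near $x_1$, with equality at $x_1$. We claim that
\begin{equation} \label{e17}
\vert\nabla\phi(x_1)\vert\leq\kappa=(V(x_1)-E)_+^{1/2}.
\end{equation}
Assume on the contrary that $\gamma=\vert\nabla\phi(x_1)\vert>\kappa$. Then $b=\psi_a(x_1)>-a$, since otherwise $\phi$ would have a local minimum at $x_1$. We use the notations of Lemma \ref{l3} with $e=-\nabla\phi(x_1)/\gamma$. We take $\ell\leq\sigma$, so that $\ell^2\leq r$, and $\ell$ small compared to $a+b$. The constants $C$ below do not depend on $\sigma$ and $\ell$. Taylor's formula gives
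\begin{equation} \label{e18}
\psi\leq b+Cr\ \text{ on }B(x_1,6r),\qquad\psi\leq b-\gamma\ell+Cr\ \text{ on }B(x_2,4r).
\end{equation}
Choose a rational ball $B$ with $B(x_2,r)\subset B\subset B(x_2,2r)$, and let $g=3h^2\Pi u$. Then $\Vert g\Vert\leq1$ and $u=Gg+Gf$, where $Gf$ is $\CO(h^{-4}e^{-a/h})$ in $H^2$. By \eqref{e15}, \eqref{e18} and interior elliptic estimates,
\begin{equation} \label{e19}
\Vert\Psi_g\Vert_{H^1(B)}\leq e^{(b-\gamma\ell+Cr)/h}.
\end{equation}

We now bound the singular values of $d\Psi_g$ from below. By Lemma \ref{l2} $i)$, there is a real solution $\widetilde u$ of $(P-\lambda)\widetilde u=0$ in $B(x_1,5r)$ with
\begin{equation} \label{e20}
\Vert\widetilde u-u\Vert_{L^2(B(x_1,5r))}+\Vert\widetilde u-Gg\Vert_{L^2(B(x_1,5r))}\leq e^{(-a+Cr)/h}.
\end{equation}
Using $\psi(x_1)=b$, \eqref{e15}, \eqref{e18} and elliptic estimates, we get
\[
e^{(b-Cr)/h}\leq\sup_{B(x_1,r)}\vert\widetilde u\vert\leq\sup_{B(x_1,2r)}\vert\widetilde u\vert\leq e^{(b+Cr)/h}.
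\]
Let $\varphi\in\CF$ with $\Pi G\varphi=0$. The real or the imaginary part of $G\varphi$ satisfies \eqref{e14}, up to a change of $C$, and solves the homogeneous equation in $B(x_1,3r)$. Lemma \ref{l2} $iii)$ then provides $\alpha\in\CA$, with $\supp W_\alpha\subset B(x_1,2r)$, such that
\[
\Big\vert\int W_\alpha\,\widetilde u\,(G\varphi)\,dx\Big\vert\geq e^{(b-\kappa\ell-Cr)/h}\vert\varphi\vert .
\]
By \eqref{e20} and the upper bound in \eqref{e14}, we can replace $\widetilde u$ by $Gg$ in this inequality. From \eqref{e11}, the transpose of $d\Psi_g$ is thus bounded from below by $e^{(b-\kappa\ell-Cr)/h}$ on $\CF\cap\ker\Pi G$. We may take $c$ rational. By Lemma \ref{l1}, this space has dimension at least $2ch^{1-n}-o(h^{1-n})\geq k$. Since complexification does not change the singular values,
\begin{equation} \label{e21}
s_k(d\Psi_g)\geq e^{(b-\kappa\ell-Cr)/h}.
\end{equation}
We choose $\sigma$ so small that $3C\sigma<\gamma-\kappa$, and then $\ell$. By \eqref{e19} and \eqref{e21}, there exist rational numbers $\beta,\varepsilon>0$ such that \eqref{e12} holds for $h$ small. The rank condition follows from Lemma \ref{l1}. Infinitely many pairs of $\CG_A$ are then bad, which contradicts \eqref{e13}. This proves \eqref{e17}.

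\emph{Step 2.} We deduce a Lipschitz bound away from $\{V=E\}$, as in the theory of viscosity solutions. Assume that the closure of $B(y,2\varrho)$ does not meet $\{V=E\}$, and let $\Lambda$ be larger than the maximum of $(V-E)_+^{1/2}$ on it. Let $\zeta$ be smooth and nondecreasing on $[0,2\varrho[$, zero on $[0,\varrho]$, and tending to $+\infty$ at $2\varrho$. The function
\[
\psi_a(x)-\Lambda\vert x-y\vert-\zeta(\vert x-y\vert)
\]
attains its maximum in $B(y,2\varrho)$. By \eqref{e17}, it can do so only at $y$. Hence $\psi_a(x)\leq\psi_a(y)+\Lambda\vert x-y\vert$ for $\vert x-y\vert\leq\varrho$. It follows that $\psi_a$ is locally Lipschitz on $\{V\neq E\}$, with $\vert\nabla\psi_a\vert\leq(V-E)_+^{1/2}$ almost everywhere.

\emph{Step 3.} Let $V(x_0)=E$. Since $\{V=E\}$ is a smooth hypersurface, $\psi_a$ has a limit at $x_0$ from each side. By semicontinuity, both limits are at most $b=\psi_a(x_0)$, and they are equal to $b$ if $b=-a$. Assume $b>-a$. For $r$ small, take an exact solution $\widetilde u$ in $B(x_0,5r)$ close to $u$, as in \eqref{e20}. For $h$ small, its suprema on $B(x_0,r)$ and $B(x_0,2r)$ are both $e^{(b+o_r(1))/h}$, where $o_r(1)\to0$ as $r\to0$. Let $Z$ be a ball of radius $r/8$ whose double lies in $B(x_0,r)$, on a given side of the hypersurface. Lemma \ref{l2} $ii)$, elliptic estimates and \eqref{e15} show that $\psi\geq b-o_r(1)$ at some point of the closure of this double. Hence both limits are equal to $b$. Thus $\psi_a$ is locally Lipschitz on $\R^n$, and \eqref{e16} follows from the bound on its gradient.

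\emph{Step 4.} If the theorem fails, there is a sequence as above with
\begin{equation} \label{e22}
\Vert u\Vert_{L^2(\CU)}+\Vert f\Vert<e^{-(d+\varepsilon)/h}\Vert u\Vert_{L^2(\CK)} .
\end{equation}
We may assume that $h\ln\Vert u\Vert_{L^2(\CK)}$ tends to $-m$, with $m\in[0,+\infty]$. Then \eqref{e16} holds for all $0<a<m+d+\varepsilon$. If $m<+\infty$, \eqref{e15} gives a point of $\CK$ where $\psi\geq-m$. Taking $a=m+d+\varepsilon/2$ in \eqref{e16}, we get $\sup_\CU\psi\geq-m-d$, which contradicts \eqref{e15} and \eqref{e22}. If $m=+\infty$, we note that $\psi$ vanishes somewhere, by \eqref{e4} and \eqref{e15}. Since \eqref{e16} holds for all $a$, the function $\psi$ is finite everywhere. This again contradicts \eqref{e15} and \eqref{e22}.
\end{proof}

\section{Proof of the auxiliary results of Section \ref{s5}} \label{s6}

We first recall the local trace formula (see \cite[Chapters 10 and 11]{DS}). Let $\zeta\in C_0^\infty(]-1,1[)$, $\widehat\zeta(s)=\int\zeta(t)e^{-its}dt$ and $T>0$. Let $m\in C_0^\infty(T^*\R^n)$ be such that no point of $\supp m$ is fixed by $\Phi^t$ for some $0<t\leq T$. Then, locally uniformly in $\lambda$,
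\begin{equation} \label{e23}
\tr\Big(\Op(m)^*\,\widehat\zeta\Big(T\frac{P-\lambda}h\Big)\Op(m)\Big)=\frac{\zeta(0)}T(2\pi h)^{1-n}\int_{p=\lambda}\vert m\vert^2dL_\lambda+\CO(h^{2-n}),
\end{equation}
where $dL_\lambda$ is the Liouville measure.

\begin{proof}[Proof of Lemma \ref{l1}]
We first show that, almost surely, the periodic points form a null subset of $p^{-1}(E)$ for every regular energy $E$. The trajectories of energy $E$ which meet $\{\xi=0\}$ fill a set of dimension at most $n<2n-1$, and can be discarded. By Fubini's theorem, it is enough to fix $(x,e)\in\R^n\times\mathbb S^{n-1}$ and to prove that the following event has probability zero: for some $s>0$, the trajectory of $(x,se)$ is periodic and avoids $\{\xi=0\}$.

Consider such a trajectory $(x(t),\xi(t))$, with primitive period $T$. If $x(t)=x(t')$ for two different times modulo $T$, then $\xi(t')\neq\xi(t)$. We also have $\xi(t')\neq-\xi(t)$, since otherwise $\xi$ would vanish at the middle time by reversibility. As $\vert\xi(t')\vert=\vert\xi(t)\vert$, the two branches are not tangent. The self-intersections are thus isolated, and we can pick a short arc which is covered only once per period.

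If a function $W$ supported near this arc is added to $V$, the first variation of $\Phi^T(x,se)$ is
\[
-\int_0^Td\Phi^{T-t}\big(0,\nabla W(x(t))\big)\,dt .
\]
Let $e_\perp(t)$ be a smooth unit normal along the arc. We can choose $W$ such that $\nabla W(x(t))$ is any smooth compactly supported multiple of $e_\perp(t)$. The span of the variations therefore contains $d\Phi^{T-t}(0,e_\perp(t))$ and its derivative in $t$, which has the form $d\Phi^{T-t}(-2e_\perp(t),*)$. These two vectors and $H_p=d\Phi^{T-t}(2\xi(t),*)$ are linearly independent. By \eqref{e2}, the sums $\sum_\nu W(2^{-j}\nu)\theta(2^j\cdot-\nu)$ converge to $W$ in $C^1$. Hence there are two indices $\alpha,\alpha'$ such that the differential of $\Phi^T(x,se)-(x,se)$ with respect to $(\omega_\alpha,\omega_{\alpha'},T)$ is injective. In a neighborhood of the given $(\omega,s,T)$, and for fixed values of the other $\omega$'s, the zeros of this function lie on a $C^1$ curve parametrized by $s$. Its projection on the plane $(\omega_\alpha,\omega_{\alpha'})$ has measure zero. Countably many such neighborhoods cover all the cases, which proves our claim.

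We conclude as in \cite{DG}. Given $T>1$, the points of $p^{-1}(E)$ of period at most $T$ form a compact null set. Choose real $m_1,m_2\in C_0^\infty$, supported near $p^{-1}(E)$, with $m_1^2+m_2^2=1$ near $p^{-1}(E)$, such that $\supp m_1$ contains no point of period at most $T$ and $\int_{p=E}m_2^2\,dL_E\leq1/T$. A normalized eigenfunction $u$ with eigenvalue close to $E$ satisfies $\Vert\Op(m_1)u\Vert^2+\Vert\Op(m_2)u\Vert^2\geq1/2$. Take $\zeta$ with $\widehat\zeta\geq0$ and $\widehat\zeta(0)>0$. We apply \eqref{e23} to $m_1$ with the time $T$, and to $m_2$ with a small time independent of $T$. For $(h,\lambda)$ close to $(0,E)$, the number of eigenvalues in $[\lambda-2h^2,\lambda+2h^2]$ is then at most $Ch^{1-n}/T$, with $C$ independent of $T$. The statement on $\Pi$ follows from $\Vert P-P'\Vert\leq h^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l2}]
The standard Carleman estimate (see \cite[Section 7.2]{Zw}) provides a smooth weight $\phi$ on a fixed large ball such that $h^{1/2}\Vert e^{\phi/h}w\Vert\lesssim\Vert e^{\phi/h}(P-\lambda)w\Vert$ for all $w$ compactly supported in this ball. The oscillation of $\phi$ on $B_{5r}$ is $\CO(r)$, and $i)$ follows by duality.

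For $ii)$, we use \cite[Theorem 2.1]{LM}. Let $U$ solve $\operatorname{div}(A\nabla U)=0$ in a bounded domain $\Omega$, where $A$ is symmetric, elliptic and Lipschitz. Let $Z',L\Subset\Omega$ with $\vert Z'\vert>0$. Then
\[
\sup_L\vert U\vert\leq C\big(\sup_{Z'}\vert U\vert\big)^\gamma\big(\sup_\Omega\vert U\vert\big)^{1-\gamma}.
\]
The constants $C>0$ and $0<\gamma<1$ depend only on $\Omega$, on the ellipticity and Lipschitz constants of $A$, and on lower bounds for $\vert Z'\vert$ and for the distances of $Z'$ and $L$ to $\partial\Omega$. Let $q(y)=V(x_0+ry)-\lambda$ and $q_0=1+\sup\vert q\vert$. We add two variables, in the usual way: the function
\[
U(y,t,s)=u(x_0+ry)\,e^{rt/h}\cos(rs/h)
\]
solves $\Delta_yU+(q_0-q)\partial_t^2U+q_0\partial_s^2U=0$ in $\Omega=B(0,2)\times]-2,2[^2$. We take for $Z'$ the product of the rescaled set $Z$ with $[-1,1]^2$, and $L=\overline{B(0,1)}\times\{(0,0)\}$. This gives
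\[
\sup_{B_r}\vert u\vert\leq Ce^{2r/h}\big(\sup_Z\vert u\vert\big)^\gamma\big(\sup_{B_{2r}}\vert u\vert\big)^{1-\gamma},
\]
and $ii)$ follows. Note that $r$ may depend on $h$ in this statement.

We now prove $iii)$. By $ii)$, the set where $\vert u\vert$ is smaller than half of the lower bound in $ii)$ occupies less than a third of $B_r$, and the same holds for $v$. Hence there exists $x'\in B_r$ such that
\begin{equation} \label{e24}
\vert u(x')v(x')\vert\geq e^{-C(K+1)r/h}\sup_{B_r}\vert u\vert\,\sup_{B_r}\vert v\vert .
\end{equation}
Let $M(\varrho)=\sup_{B(x',\varrho)}\vert u\vert\,\sup_{B(x',\varrho)}\vert v\vert$. For $\varrho\leq h$, we have $\vert u(x')v(x')\vert\leq M(\varrho)\leq e^{\CO(1/h)}\vert u(x')v(x')\vert$. By the pigeonhole principle, one of the radii $\varrho=2^{-j}h$ with $1\leq j\leq h^{-1/2}$ satisfies $M(2\varrho)\leq e^{\CO(h^{-1/2})}M(\varrho)$. Both $u$ and $v$ thus satisfy the hypothesis of $ii)$ on $B(x',\varrho)$ with $N=\CO(h^{-1/2})$. As before, there is a point $x''\in B(x',\varrho)$ at which
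\[
\vert u(x'')\vert\geq e^{-\CO(h^{-1/2})}\sup_{B(x',2\varrho)}\vert u\vert\qquad\text{and}\qquad\vert v(x'')\vert\geq e^{-\CO(h^{-1/2})}\sup_{B(x',2\varrho)}\vert v\vert .
\]
Since $\varrho\leq h$, we have $\vert\nabla u\vert\lesssim\varrho^{-1}\sup_{B(x',2\varrho)}\vert u\vert$ on $B(x',3\varrho/2)$, and similarly for $v$. Therefore, on a ball of center $x''$ and radius $e^{-\CO(h^{-1/2})}$, the product $uv$ has a constant sign and satisfies $\vert uv\vert\geq e^{-\CO(h^{-1/2})}\vert u(x')v(x')\vert$. As $J\geq h^{-3/5}$, this ball contains the support of some $W_\alpha$ with $\alpha=(J,\nu)$. We conclude with $W_\alpha\geq0$, $\int W_\alpha=e^{-o(1/h)}$ and \eqref{e24}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l3}]
We write $v=G\varphi$. Recall that $(P-\lambda)v=\varphi$, and that $G$ is polynomially bounded from $H^{-2}$ to $L^2$.

\emph{The allowed case, $V(x_1)<E$.} Here $\kappa=0$, and the upper bound in \eqref{e14} follows from elliptic estimates. The lower bound comes from the conservation of the flux along a beam going from $x_2$ to $x_1$.

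Let $\rho_0=(x_2,\xi_0)\in p^{-1}(E)$ with $\xi_0$ pointing towards $x_1$, and let $T=\ell/(2\vert\xi_0\vert)$. At time $T$, the trajectory of $\rho_0$ is at distance $\CO(\ell^2)$ from $x_1$. For $\ell$ small, there exist $0<\delta<T/4$ and a neighborhood $\mathcal N$ of $\rho_0$, lying over $B(x_2,r/2)$, with the following properties: $\Phi^t(\mathcal N)$ lies over $B(x_1,r/2)$ for $\vert t-T\vert\leq\delta$, it is disjoint from $\mathcal N$ for $\delta\leq t\leq T+\delta$, and no point of $\mathcal N$ has a period less than $T$. Take $m\in C_0^\infty(\mathcal N)$ with $m(\rho_0)=1$. Let $M$ be the product of $\Op(m)$, on the left, by a function of $C_0^\infty(B(x_2,r))$ equal to $1$ on $B(x_2,r/2)$. Thus $M=\Op(m)+\CO(h^\infty)$ in trace norm.

Let $\chi\in C_0^\infty(]-T-\delta,T+\delta[)$ be real, even and equal to $1$ on $[-T+\delta,T-\delta]$. With $U_t=e^{-it(P-\lambda)/h}$, we set
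\[
\mathcal T=\int_\R\chi(t)\,M^*U_tM\,dt .
\]
This operator is selfadjoint and uniformly bounded. By Egorov's theorem, the times $\vert t\vert\geq\delta$ contribute $\CO(h^\infty)$ in trace norm. Then \eqref{e23} gives $\tr\mathcal T\gtrsim h^{1-n}$. The eigenvalues $\mu_j$ of $\mathcal T$ satisfy $\sum\vert\mu_j\vert^{1/2}\lesssim\Vert M\Vert_{\tr}\lesssim h^{-n}$. Those in $[0,h^4]$ thus contribute $\CO(h^{2-n})$ to the trace. Hence, for some $c>0$, at least $2ch^{1-n}$ eigenvalues are larger than $h^4$. The operator $M$ is injective on the corresponding spectral subspace. We define $\CF$ as the set of the $\varphi=Mf$ with $f$ in this subspace, and $\vert\varphi\vert=\Vert f\Vert$.

For such a $\varphi$, let
\[
w=\frac ih\int_0^\infty\chi(t)U_t\varphi\,dt,\qquad\varphi'=\int_0^\infty\chi'(t)U_t\varphi\,dt .
\]
Then $(P-\lambda)w=\varphi+\varphi'$. Pairing with $v$ gives $\<\varphi,v\>+\<\varphi',v\>=\<w,\varphi\>$. Since $G$ is selfadjoint, $\<\varphi,v\>$ is real, and so
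\[
\im\<\varphi',v\>=\im\<w,\varphi\>=\frac1{2h}\<\mathcal Tf,f\>\geq\frac{h^3}2\vert\varphi\vert^2 .
\]
Now $\Vert\varphi'\Vert\lesssim\vert\varphi\vert$, the function $\varphi'$ is $\CO(h^\infty)\vert\varphi\vert$ outside $B(x_1,r)$, and $\Vert v\Vert\lesssim h^{-2}\vert\varphi\vert$. Therefore $\Vert v\Vert_{L^2(B(x_1,r))}\gtrsim h^3\vert\varphi\vert$, which implies the lower bound in \eqref{e14}.

\emph{The forbidden case, $V(x_1)>E$.} We use Euclidean coordinates $(\tau,y)\in\R\times\R^{n-1}$ in which $x_2=0$ and $x_1=(\ell,0)$. We may assume $\vert\lambda-E\vert\leq\ell$. There is then a smooth function $q$, equal to $V-\lambda$ on $B(0,4\ell)$, such that
\[
(\kappa-C\ell)^2\leq q\leq(\kappa+C\ell)^2\qquad\text{and}\qquad\vert\nabla q\vert\leq C\qquad\text{on }\R^n .
\]
Let $\CF$ be the set of the single layers $\varphi=\delta(\tau)f(y)$, where $f$ is a combination of the Dirichlet eigenfunctions of $-h^2\Delta_y$ on $\{\vert y\vert<r/2\}$ with eigenvalue at most $\ell$. We set $\vert\varphi\vert=\Vert f\Vert_{L^2}$. By Weyl's law, $\dim\CF\geq2ch^{1-n}$ for some $c>0$. Since $P$, $\Pi$ and $G$ are real, we can assume that $f$ is real, with $\Vert f\Vert_{L^2}=1$.

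Let $\widetilde v=(-h^2\Delta+q)^{-1}\varphi\in H^1(\R^n)$. The difference $v-\widetilde v$ is polynomially bounded and solves the homogeneous equation in $B(0,4\ell)$. By the maximum principle, it is $\CO(h^{-C}e^{-2(\kappa-C\ell)\ell/h})$ on $B(0,3\ell/2)$. It is thus enough to prove \eqref{e14} for $\widetilde v$. Comparing with the fundamental solution of $-h^2\Delta+(\kappa-C\ell)^2$, we get
\begin{equation} \label{e25}
\vert\widetilde v(x)\vert\leq h^{-C}e^{-(\kappa-C\ell)\dist(x,\supp\varphi)/h}\qquad\text{for }\dist(x,\supp\varphi)\geq r .
\end{equation}
This gives the upper bound, provided $\ell\leq\sigma$.

For the lower bound, let $\CQ(w)=\int h^2\vert\nabla w\vert^2+qw^2$. For $\tau\geq0$, we define
\[
I(\tau)=\int\widetilde v(\tau,y)^2dy,\qquad D(\tau)=\iint_{\tau'>\tau}\big(h^2\vert\nabla\widetilde v\vert^2+q\widetilde v^2\big)\,d\tau'dy .
\]
The function $w=e^{-\kappa\vert\tau\vert/h}f(y)$ satisfies $\CQ(w)\leq2h(\kappa+C\ell)$. We test the equation of $\widetilde v$ against $w$ and against $\widetilde v$. The Cauchy--Schwarz inequality gives $1\leq\CQ(\widetilde v)\CQ(w)$ and $\CQ(\widetilde v)\leq I(0)^{1/2}$. Therefore
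\[
I(0)\gtrsim h^{-2}\qquad\text{and}\qquad\frac{\CQ(\widetilde v)}{I(0)}\leq\frac1{\CQ(\widetilde v)}\leq2h(\kappa+C\ell).
\]
Since $h^2(\partial_\tau\widetilde v)^2+q\widetilde v^2\geq h(\kappa-C\ell)\partial_\tau(\widetilde v^2)$, the half-space $\tau<0$ contributes at least $h(\kappa-C\ell)I(0)$ to $\CQ(\widetilde v)$. Hence $D(0)\leq h(\kappa+C\ell)I(0)$.

We propagate this bound following \cite{AN}. For $\tau>0$, the equation gives
\[
D=-h^2\int\widetilde v\,\partial_\tau\widetilde v\,dy=-\frac{h^2}2I',\qquad\int\big(h^2(\partial_\tau\widetilde v)^2-h^2\vert\nabla_y\widetilde v\vert^2-q\widetilde v^2\big)dy=\iint_{\tau'>\tau}(\partial_\tau q)\,\widetilde v^2 .
\]
The second identity implies $D'\leq-2h^2\int(\partial_\tau\widetilde v)^2dy+CD$. Combining with the first one and the Cauchy--Schwarz inequality, we obtain $(D/I)'\leq CD/I$. Thus $D/I\leq h(\kappa+C\ell)$ on $[0,2\ell]$, and
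\begin{equation} \label{e26}
I(\tau)^{1/2}\gtrsim h^{-1}e^{-(\kappa+C\ell)\tau/h}\qquad\text{for }0\leq\tau\leq2\ell .
\end{equation}
If $\ell\leq\tau\leq\ell+r/10$ and $\vert y\vert\geq9r/10$, the distance from $(\tau,y)$ to $\supp\varphi$ is at least $\tau+\sigma^2\ell/20$. For $\ell$ small compared to $\sigma^2$, \eqref{e25} shows that these points give a negligible contribution to \eqref{e26}. The remaining points $(\tau,y)$, with $\vert y\vert<9r/10$, belong to $B(x_1,r)$. This proves the lower bound in \eqref{e14}.
\end{proof}

\end{document}
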